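# A Peano continuum in $\mathbb R^3$ with torsion in its fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a two-dimensional Peano continuum $X\subset\mathbb R^3$ and a loop in $X$ that has order exactly two in both $\pi_1(X)$ and the singular homology group $H_1(X;\mathbb Z)$. This settles the torsion problem for subsets of $\mathbb R^3$ and disproves a conjecture of Conner, Herfort, Kent and Pavešić.

## 1. Introduction

Can the fundamental group, or the first singular homology group, of a subset of $\mathbb R^3$ contain a nontrivial element of finite order? This is a long-standing question; see for example [MO]. The known results exclude torsion in special cases.

* Papakyriakopoulos [P] proved that connected open subsets of $\mathbb R^3$ have torsion-free fundamental group. Their first homology is torsion-free by Alexander duality. Both facts pass to neighbourhood retracts.
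* Fundamental groups of one-dimensional separable metric spaces (Curtis–Fort [CF]) and of arbitrary planar sets (Fischer–Zastrow [FZ]) are torsion-free.
* Eda [E2] computed $H_1$ for all one-dimensional Peano continua. It is torsion-free.
* Conner, Herfort, Kent and Pavešić [CHKP] proved in 2026 that a Peano continuum $X\subset\mathbb R^3$ has $H_1(X)\cong\mathbb Z^\lambda\oplus K$, with $\lambda$ countable and $K$ cotorsion. Their Conjecture 3 states that $K$ is trivial or isomorphic to $\mathbb Z^{\mathbb N}/\bigoplus_{\mathbb N}\mathbb Z$. This would make $H_1(X)$ torsion-free.

To my knowledge, no example with torsion was known for either group.

**Theorem.** *There are a two-dimensional Peano continuum $X\subset\mathbb R^3$ and a loop $u$ in $X$ such that $u^2$ is null-homotopic in $X$ and $u$ is not null-homologous in $X$. Hence $\pi_1(X)$ and $H_1(X;\mathbb Z)$ both contain an element of order two.*

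In particular, Conjecture 3 of [CHKP] is false. By [CF] and [FZ], neither the dimension of $X$ nor that of the ambient space can be lowered.

**Method.** The construction has a parallel in Brazas's work on dense products [B]. He attaches 2-cells to a one-dimensional continuum so that every factor of a densely ordered product of loops dies while the product survives. His proof of survival is order-theoretic: everything killed has its winding numbers supported on a scattered suborder.

Our loop $u$ is likewise a transfinite product of null-homotopic loops. It survives for a similar reason, with finite unions of intervals in place of scattered suborders.

The main ingredient is to put two circular orders on the same countable set of small loops. The *spherical* order is used to embed $X$ in $\mathbb R^3$. The *projective* order is used to multiply the loops, and it yields the relation of the projective plane. The orders are free to differ because all the small loops pass through one point.

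The induction in Section 2 is modelled on the Arnoux–Rauzy induction and the Arnoux–Yoccoz examples [AR, AY]; see also [DHS]. Step 2 of Section 5 adapts the classical proof that a first-return map of an interval exchange is an interval exchange. An algebraic precursor, not used below, is the theorem of Kharlampovich and Myasnikov [KM] that, in a free group, the commutator length of $g$ is not bounded in terms of that of $g^2$.

## 2. Two circular orders on one line

An *interval* of a linearly ordered set is a convex subset. For disjoint linearly ordered sets $I,J$, write $IJ$ for their concatenation and $\overline I$ for the reverse of $I$.

A *circular order* is a linear order considered up to rotations $IJ\sim JI$. Subsets inherit circular orders. An *arc* is an interval in some representative, and a nonempty proper arc has a well-defined linear order. A set is *tame* if it is a finite union of arcs. Tame sets form a Boolean algebra.

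A *marked involution* on a set $D$ is a pair $(\iota,P)$, where $\iota$ is an involution of $D$ and $D=P\sqcup\iota P$. Suppose $D$ is circularly ordered. We call $(\iota,P)$

* a *reflection* if the circular order is $P\,\overline{\iota P}$ for some linear order on $P$;
* a *half-turn* if the circular order is $P\,\iota P$ for some linear order on $P$.

Here $\iota P$ carries the order transported by $\iota$. Both properties survive reversal of the circular order and restriction to an $\iota$-invariant subset. A reflection reverses the circular order, and a half-turn preserves it.

**Proposition 1.** *There are a countable set*
$$L=D_0=D_1\sqcup D_2\sqcup D_3\sqcup D_4,$$
*marked involutions $(\iota_i,P_i)$ on $D_i$ for $0\le i\le4$, and two circular orders on $L$, called spherical and projective, with the following properties. Write $b=\iota_0$ and $a=\iota_1\cup\dots\cup\iota_4$.*

* **(L1)** *$D_1,\dots,D_4$ are arcs in both orders.*
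* **(L2)** *Each $(\iota_i,P_i)$ is a reflection in both orders, except that $(\iota_0,P_0)$ is a half-turn in the projective order.*
* **(L3)** *Join each $x\in P_i$ to $\iota_ix$ by an edge of type $i$. The resulting graph on $L$ is a bi-infinite line. At neither end is the sequence of types eventually periodic.*
* **(L4)** *No function $\eta:L\to\mathbb Z/2$ whose support is tame in the projective order satisfies*
$$\eta(ax)=\eta(x),\qquad \eta(bx)=\eta(x)+1$$
*for all but finitely many $x$.*

We build finite approximations and pass to a limit.

### Systems and expansions

A *system* consists of the following data.

1. A set $S=S_0$ with two circular orders, spherical and projective.
2. A partition $S=A_1\sqcup\dots\sqcup A_4$ into nonempty sets that are arcs in both orders. We put $S_j=A_j\cup\{*_j\}$, with the two circular orders obtained by collapsing $S\setminus A_j$ to a point $*_j$.
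3. Marked involutions $(\iota_k,P_k)$ on $S_k$ for $0\le k\le4$, and a *twisted index* $\tau\in\{0,\dots,4\}$.

We require each marked involution to be a reflection in both orders, except that $(\iota_\tau,P_\tau)$ is a half-turn in the projective order.

The *graph* of the system has vertex set $S\cup\{*_1,\dots,*_4\}$ and an edge of type $k$ from each $x\in P_k$ to $\iota_kx$. Each star has degree one. Each point of $S$ meets one edge of type $0$ and one edge of nonzero type.

Given a system $\mathcal S'$ and $i\in\{1,\dots,4\}$, we define its *expansion $\mathcal S$ at $i$*. Put
$$R=S'\setminus A_i',\qquad y=\iota_i'(*_i)\in A_i',$$
and let $\widehat R=\{\hat x:x\in R\}$ be a new copy of $R$.

In each order, $S'$ is obtained from $S_i'$ by replacing $*_i$ with the arc $R$. Obtain $S$ by also replacing $y$ with the arc $\widehat R$. Order $\widehat R$ oppositely to $R$, with one exception: if $\tau'=i$, then in the projective order $\widehat R$ is ordered like $R$. The remaining data are as follows.

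* The involution $\iota_0$ equals $\iota_i'$ on $A_i'\setminus\{y\}$ and exchanges $x$ with $\hat x$ for $x\in R$. Exactly one of $*_i,y$ belongs to $P_i'$. Replace it by $R$ or $\widehat R$, respectively, to obtain $P_0$.
* Put $A_i=S'\setminus\{y\}$. Renaming $y$ as $*_i$ identifies $S'$ with $S_i$ in both orders. Give $S_i$ the marked involution $(\iota_0',P_0')$.
* For $j\notin\{0,i\}$, let $A_j\subset\widehat R$ be the copy of $A_j'$. In each order, $S_j$ is a copy of $S_j'$, possibly reversed. Give it the copied marked involution.

The rule for ordering $\widehat R$ makes $(\iota_0,P_0)$ a marked involution of the same kind as $(\iota_i',P_i')$, in each order. So $\mathcal S$ is a system. Its twisted index is the image of $\tau'$ under the transposition $(0\ i)$.

The effect of expansion on the graph is as follows.

> **(E)** The pendant edge from $*_i$ to $y$ is deleted, and $y$ is renamed $*_i$. The types $0$ and $i$ are interchanged. Then, for $j\notin\{0,i\}$, each edge of type $j$ between $x,z\in R$ becomes the path $x,\hat x,\hat z,z$, with types $0,j,0$. The edge from $x$ to $*_j$ becomes the path $x,\hat x,*_j$.

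### Passing to the limit

Let $\mathcal F_0$ be the system with $S=\{1,2,3,4\}$, both orders equal to $1234$, and
$$A_j=P_j=\{j\},\quad \iota_j=(j\ *_j),\quad P_0=\{1,2\},\quad \iota_0=(1\,4)(2\,3),\quad \tau=1.$$
This is a system because reflections and half-turns coincide on a two-point set. Let $\mathcal F_n$ be the expansion of $\mathcal F_{n-1}$ at the index $i\equiv n\pmod4$.

By (E), the graph of every $\mathcal F_n$ is a disjoint union of two paths. Each expansion adds at least two vertices. The twisted index of $\mathcal F_1$ is $0$, and it returns to $0$ after every five further expansions.

Fix a nonprincipal ultrafilter on $\mathbb N$. For $m\ge0$, let $\mathcal S^m$ be the ultraproduct over $n$ of the systems $\mathcal F_{20n+1-m}$, which are defined for all large $n$. Ultraproducts commute with finite disjoint unions, and with concatenation and reversal of linear orders. Hence:

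* each $\mathcal S^m$ is a system;
* $\mathcal S^m$ is the expansion of $\mathcal S^{m+1}$ at the index $i_m\equiv1-m\pmod4$;
* the twisted index of $\mathcal S^0$ is $0$.

Choose a middle vertex of a longest path in each $\mathcal F_{20n+1}$. These choices define a vertex of $\mathcal S^0$ whose component is a bi-infinite line. Let $L$ be the vertex set of this line. It contains no star.

Put $D_j=A_j\cap L$, and restrict the orders and marked involutions of $\mathcal S^0$ to $L$. This gives (L1), (L2) and the first assertion of (L3).

### Proof of the remaining assertions

A *ray* is a one-way infinite simple path containing no star. A *sign function* on a ray $\rho$ is a function $\varepsilon$ from its vertices to $\mathbb Z/2$ that changes value exactly across the edges of twisted type. It is unique up to adding a constant.

Let $\rho$ be a ray in $\mathcal S^m$, and put $i=i_m$. By (E), the vertices of $\rho$ in $A_i$ form a ray $\rho'$ in $\mathcal S^{m+1}$, and $\varepsilon$ restricts to a sign function on $\rho'$. For $j\notin\{0,i\}$, the map $x\mapsto\hat x$ matches $\rho'\cap A_j'$ with $\rho\cap A_j$ up to finitely many points, and it changes $\varepsilon$ by a constant.

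We prove four statements for all $m$ and all rays $\rho$ in $\mathcal S^m$.

**(a)** *Each $\rho\cap A_j$ is infinite. Hence every type occurs infinitely often on $\rho$.*

Induct on the least $d\ge0$ with $i_{m+d}=j$. If $d=0$, then $\rho\cap A_j=\rho'$. If $d>0$, apply the induction hypothesis to $\rho'$ and use $x\mapsto\hat x$.

**(b)** *On each $\rho\cap A_j$, the function $\varepsilon$ takes both values infinitely often.*

Use the same induction. When $d=0$, the ray $\rho'$ crosses infinitely many twisted edges by (a).

**(c)** *The type sequence of $\rho$ is not eventually periodic.*

Suppose it has eventual period $p$. By (a), a period contains $k\ge1$ symbols outside $\{0,i\}$. Apart from an initial segment, the type sequence of $\rho'$ is obtained by replacing each of the disjoint triples $0j0$, $j\notin\{0,i\}$, by $j$, and then interchanging $0$ and $i$. It therefore has the smaller positive eventual period $p-2k$. Repeating gives an infinite descent, which is impossible. This completes (L3).

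**(d)** For a finite set $F\subset\rho$, count the changes of $\varepsilon$ as one goes once around $F$ in the projective order. Let $\operatorname{var}(\rho)$ be the supremum of these counts. *Then $\operatorname{var}(\rho)=\infty$.*

Suppose $F\subset\rho'$ has $k$ changes. At least $k-1$ of them occur when $F$ is read linearly along the arc $A_i$. By (b), each of the other three arcs contains two points of $\rho$ with different signs. Adding these six points gives at least $k+2$ changes. Thus $\operatorname{var}(\rho)\ge\operatorname{var}(\rho')+2$, and iteration proves (d).

Finally, a function $\eta$ as in (L4) would restrict to a sign function on some ray $\rho\subset L$. If its support were a union of $k$ arcs, then $\operatorname{var}(\rho)\le2k$, contradicting (d). This proves Proposition 1. ∎

## 3. The continuum

The space $X$ will consist of a wedge of five discs and one infinitely long tube. The tube runs along the rims of the discs, touches them along a seam, and shrinks towards both of its ends. This section uses only the spherical order.

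We need two elementary facts. First, every countable linear or circular order can be realized by pairwise disjoint nondegenerate closed arcs in an interval or a circle. Second, two realizations of the same circular order on the boundary circles of an annulus can be joined by pairwise disjoint rectangles. For the second fact, cut both circles at the initial point of one chosen arc and interpolate all endpoints linearly.

### A strip on a handlebody

Let $B$ be a cube with centre $o$. In its top face, choose disjoint round discs $\Delta_0,\dots,\Delta_4$ and four disjoint bands, the $j$th joining $\partial\Delta_0$ to $\partial\Delta_j$. Arrange the bands around $\Delta_0$ in the spherical order of the arcs $D_j$.

By (L1), we can realize the spherical order of $L$ on $\partial\Delta_0$ so that the arcs indexed by $D_j$ lie in the end of the $j$th band. Extend them along that band as parallel rectangles. For every $i$, the rectangles indexed by $D_i$ now meet $\partial\Delta_i$ in the spherical order or its reverse. By (L2), this order has the form $P_i\overline{\iota_iP_i}$.

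Inside $\Delta_i$, choose disjoint round discs $\Delta_i^+$ and $\Delta_i^-$ that are mirror images in a diameter $m_i$. Let $\delta_i$ be the shortest segment joining them. Continue the rectangles across a thin collar of $\partial\Delta_i$ so that:

* those indexed by $P_i$ arrive in a closed arc strictly on the $\Delta_i^+$ side of $m_i$;
* the one indexed by $\iota_ix$ arrives at the mirror image of the one indexed by $x$.

Continue the first family along a band to $\partial\Delta_i^+$, staying on that side and avoiding $\delta_i$. Continue the second family as its mirror image.

We obtain pairwise disjoint rectangles $Q_x$, $x\in L$, in the surface
$$\Sigma=\partial B\setminus\bigcup_i\operatorname{int}(\Delta_i^+\cup\Delta_i^-).$$

Now rotate $\Delta_i^+$ about $m_i$ through the angle $\pi$, above the cube. It sweeps out a 1-handle ending on $\Delta_i^-$. Let $M\subset\mathbb R^3$ be the union of $B$ and these five disjoint handles.

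For $x\in P_i$, the end of $Q_x$ on $\partial\Delta_i^+$ sweeps out a rectangle joining $Q_x$ to $Q_{\iota_ix}$. An endpoint of $\delta_i$ sweeps out a semicircle. Together with $\delta_i$, it forms a simple closed curve $c_i\subset\partial M$. This curve bounds a flat half-disc $K_i$ with $K_i\cap M=c_i$.

Number the vertices of the line $L$ consecutively as $(x_n)_{n\in\mathbb Z}$. By (L3), all the rectangles fit together to give a continuous injection
$$e:\mathbb R\times[0,1]\longrightarrow\partial M\setminus\bigcup_ic_i .$$
We parametrize it so that $e([2n,2n+1]\times[0,1])=Q_{x_n}$, and so that for $s\in[2n+1,2n+2]$ the arc $e(s,\cdot)$ moves along the appropriate handle by rotation at constant speed.

### Definition of $X$

The handlebody $M$ has a spine $G$ that is a wedge of five loops $\gamma_0,\dots,\gamma_4$ at $o$. The loop $\gamma_i$ runs through the $i$th handle from $\Delta_i^+$ to $\Delta_i^-$.

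Define $q:\partial M\to G$ by sending $\Sigma$ to $o$ and sending the meridian of the $i$th handle at angle $\pi t$ to $\gamma_i(t)$. Then $M$ is the mapping cylinder of $q$. That is, there is a continuous map
$$\Phi:\partial M\times[0,1]\to M,\qquad \Phi(z,0)=q(z),\quad\Phi(z,1)=z,$$
which takes $\partial M\times(0,1]$ homeomorphically onto $M\setminus G$. On $\Sigma$, use the segments to $o$. The rest of $M$ consists of five solid cylinders whose end discs are the cones from $o$ on the circles $\partial\Delta_i^\pm$; on these, use the radii.

For $s\in\mathbb R$, let $C_s$ be the image of the boundary of the unit square under
$$(v,r)\longmapsto\Phi\Big(e(s,v),\ \frac{r}{2+|s|}\Big).$$
The side $r=0$ collapses to a point, because $q(e(s,v))$ does not depend on $v$. So $C_s$ is a parametrized circle meeting $G$ in exactly one point. These circles vary continuously with $s$ and are pairwise disjoint outside $G$. By uniform continuity of $\Phi$, their diameters tend to $0$ as $|s|\to\infty$.

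Define
$$Y=G\cup\bigcup_{s\in\mathbb R}C_s,\qquad X=Y\cup\bigcup_{i=0}^4\big(\Phi(c_i\times[0,1])\cup K_i\big)\subset\mathbb R^3 .$$

### The structure of $X$

The set $E=\bigcup_nC_{2n}$ is a Hawaiian earring based at $o$. We index its circles by $L$, with $C_{2n}$ corresponding to $x_n$. Let $E_i\subset E$ be the union of the circles indexed by $P_i$. We also write $\iota_i:E_i\to E$ for the embedding that carries circle $x$ to circle $\iota_ix$, preserving parametrizations.

The space $X$ is assembled in three stages.

1. The union $V$ of the circles $C_s$ with $s\in\bigcup_n[2n,2n+1]$ is a copy of $(E\times[0,1])/(\{o\}\times[0,1])$. It strongly deformation retracts to $E$.
2. The space $Y$ is obtained from $V$ by attaching the five cylinders $E_i\times[0,1]$ along their ends, with $\{o\}\times[0,1]$ becoming $\gamma_i$. After retracting $V$ to $E$, the two attaching maps become the inclusion and $\iota_i$.
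3. The space $X$ is obtained from $Y$ by attaching one 2-cell along each $\gamma_i$.

These descriptions agree with the subspace topology from $\mathbb R^3$. In each stage the natural map from the compact model is a bijection, since $e$ is injective and avoids the curves $c_i$. In stages 1 and 2 this map is continuous on the part swept out by any finite number of circles, and the diameters of the circles tend to zero, so it is continuous. In stage 3 continuity is immediate. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism.

Thus $X$ is a connected Hausdorff quotient of a finite disjoint union of Peano continua, so it is a Peano continuum. It is two-dimensional by the countable closed sum theorem.

**Lemma 2.**

1. *Every loop $v$ in $E_i$ based at $o$ satisfies $[v]=[\iota_i v]$ in $\pi_1(X,o)$.*
2. *Every element of the kernel of $H_1(E)\to H_1(X)$ has the form $\sum_{i=0}^4(\iota_{i*}z_i-z_i)$ with $z_i\in H_1(E_i)$.*

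*Proof.* The $i$th cylinder gives $v\simeq\gamma_i\cdot\iota_iv\cdot\gamma_i^{-1}$, and $\gamma_i$ is null-homotopic in $X$. This proves (1).

For (2), cover $Y$ by the two open sets
$$Y\setminus\bigcup_i\big(E_i\times\{\tfrac12\}\big)\qquad\text{and}\qquad\bigsqcup_iE_i\times(0,1).$$
The first deformation retracts to $E$. The Mayer–Vietoris sequence shows that the kernel of $H_1(E)\to H_1(Y)$ consists of the stated sums.

The kernel of $H_1(Y)\to H_1(X)$ is generated by the classes $[\gamma_i]$. Collapsing each $C_s$ to its point on $G$ gives a retraction $Y\to G$. It kills the image of $H_1(E)$ and sends the classes $[\gamma_i]$ to a basis of $H_1(G)$. So attaching the 2-cells kills no further element of $H_1(E)$. ∎

## 4. A loop whose square is null-homotopic

We recall the standard description of $\pi_1(E,o)$ [MM, E1, CC].

A *word* is a linearly ordered set of positions, each carrying a letter $x^{\pm1}$ with $x\in L$, such that each $x$ occurs only finitely often. A word defines a homotopy class of loops in $E$: traverse the indicated circles in the indicated order. Concatenation and inversion of words correspond to the group operations.

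A word is *null* if, for every finite $F\subset L$, deleting the letters outside $F$ leaves a word that is trivial in the free group on $F$. A word is *reduced* if no nonempty interval of it is null. We use the following two facts from the cited papers.

* A word represents the identity of $\pi_1(E,o)$ if and only if it is null.
* Every element of $\pi_1(E,o)$ is represented by a reduced word.

From now on, $L$ carries the **projective** order. Since its graph is a line, there is a function $\sigma:L\to\{\pm1\}$ with
$$\sigma(bx)=\sigma(x),\qquad\sigma(ax)=-\sigma(x).$$
For a subset $I\subset L$ with a linear order, define the word
$$w(I)=\prod_{x\in I}x^{\sigma(x)}.$$
Rotating the order of $I$ conjugates $w(I)$. Give each $P_i$ a linear order as in (L2), and put
$$u=w(P_0).$$

**Proposition 3.** *$u^2=1$ in $\pi_1(X,o)$.*

*Proof.* For $j\ge1$, the circular order of $D_j$ is $P_j\overline{\iota_jP_j}$, and $\iota_j$ reverses $\sigma$. So the word read along the arc $D_j$ is conjugate to
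$$w(P_j)\cdot\iota_j(w(P_j))^{-1}.$$
This is trivial in $\pi_1(X,o)$ by Lemma 2(1). By (L1), the word read once around $L$ is conjugate to a product of these four words, so it is trivial too.

On the other hand, the circular order of $L$ is $P_0\,\iota_0P_0$, and $\iota_0$ preserves $\sigma$. So the word read around $L$ is conjugate to $u\cdot\iota_0(u)$. By Lemma 2(1), this equals $u^2$ in $\pi_1(X,o)$. ∎

## 5. The loop is not null-homologous

**Proposition 4.** *$[u]\ne0$ in $H_1(X;\mathbb Z)$.*

*Proof.* Suppose $[u]=0$. We construct a function forbidden by (L4).

By Lemma 2(2) and the Hurewicz theorem, there are reduced words $v_i$ in the letters of $P_i$, and finitely many reduced words $f_k,g_k$, such that
$$W=u\cdot\prod_{i=0}^4v_i\,\iota_i(v_i)^{-1}\cdot\prod_k f_k\,g_k\,f_k^{-1}g_k^{-1}$$
is null. Call the finitely many displayed subwords $u$, $v_i$, $\iota_i(v_i)^{-1}$, $f_k^{\pm1}$, $g_k^{\pm1}$ the *factors* of $W$. Every factor is reduced, because $u$ repeats no letter and $\iota_i$ is injective on letters.

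Let $\Omega$ be the ordered set of positions of $W$, and let $U\subset\Omega$ be the set of positions of $u$. Let $\lambda:\Omega\to L$ record the letter at each position, without its exponent. The map $\lambda$ is finite-to-one and identifies $U$ with the ordered set $P_0$.

**Step 1: two matchings.** There is a fixed-point-free involution $\mu$ of $\Omega$ that matches inverse letters and is *noncrossing*: there are no positions with $p<p'<\mu p<\mu p'$.

Indeed, for each finite $F\subset L$, free cancellation gives such a matching of the finite set $\lambda^{-1}(F)$. There are finitely many of these matchings, and they restrict to such matchings for smaller $F$. König's lemma gives $\mu$.

No two positions of the same factor are matched. Otherwise the closed interval between them would be $\mu$-invariant, hence null, although the factor is reduced.

For each ordered pair of distinct factors, consider the positions of the first that are matched into the second. Call this set a *block* if it is nonempty. The blocks form a finite partition of $\Omega$.

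Each block is an interval. To see this, let $p<p'<p''$ with $p,p''$ in one block. By the noncrossing property, $\mu p'$ lies either between $p$ and $p''$ or between $\mu p''$ and $\mu p$. The first case would match two positions of one factor. In the second case $p'$ belongs to the block. The noncrossing property also shows that $\mu$ maps each block onto another block, reversing the order.

Next, let $\beta$ be the involution of $\Omega\setminus U$ that exchanges corresponding positions of $v_i$ and $\iota_i(v_i)^{-1}$, of $f_k$ and $f_k^{-1}$, and of $g_k$ and $g_k^{-1}$. It reverses the order on each factor. Define
$$T=\beta\mu:\ \Omega\setminus\mu(U)\longrightarrow\Omega\setminus U.$$
The map $T$ is injective, and its domain is a union of blocks. It maps each of these blocks order-isomorphically onto an interval.

For $p\in U$, the *track* of $p$ is the sequence $p,Tp,T^2p,\dots$, continued as long as it is defined. Since $T$ is injective and its image misses $U$,

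$$\text{the positions }T^np\text{ are distinct for distinct pairs }(n,p)\text{ with }p\in U. \tag{1}$$

Consider the graph on $\Omega$ whose edges are given by $\mu$ and $\beta$. Points of $U$ have degree one, and all other points have degree two. If the track of $p$ ends at $T^np$, then $p^\dagger=\mu T^np\in U$ is the other endpoint of the path starting at $p$. So $p\mapsto p^\dagger$ is a fixed-point-free involution on the points of $U$ with finite track.

**Step 2: there are finitely many itineraries.** The *itinerary* of $p\in U$ is the sequence of blocks visited by its track. We claim that only finitely many itineraries occur, and that the points with a given itinerary form an interval.

For $n\ge0$, partition the set of $p\in U$ for which $T^np$ is defined according to the blocks containing $p,\dots,T^{n-1}p$. By induction on $n$, each part $J$ is an interval, and $T^n$ maps $J$ order-isomorphically onto an interval.

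By (1), the intervals $T^nJ$, taken over all $n$ and all parts $J$, are pairwise disjoint. There are finitely many cuts between consecutive blocks, and two disjoint intervals cannot straddle the same cut. So only finitely many of the intervals $T^nJ$ meet more than one block.

Hence there is $n_0\ge1$ such that every $T^nJ$ with $n\ge n_0$ lies in a single block. An itinerary is therefore determined by at most its first $n_0$ terms. This proves the claim.

**Step 3: only finitely many tracks are infinite.** The sequence
$$\lambda(p),\ \lambda(Tp),\ \lambda(T^2p),\dots$$
is a walk on the line $L$. A step through $v_i$ or $\iota_i(v_i)^{-1}$ crosses an edge of type $i$. A step through a commutator factor stays at the same vertex. The itinerary determines which of these happens at each step.

If the track is infinite, then by (1) the walk visits each vertex only finitely often. It therefore tends to one of the two ends of $L$.

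Cancelling adjacent equal symbols in the type sequence of a finite walk gives the type sequence of the direct path between its endpoints. Consequently, an infinite itinerary determines the type sequence of the ray from $\lambda(p)$ to the end that the walk approaches.

Suppose two distinct points of $U$ had the same infinite itinerary and their walks approached the same end. Then the rays from two distinct vertices to that end would have the same type sequence. That sequence would be periodic, contrary to (L3). So each infinite itinerary belongs to at most two points. By Step 2, only finitely many tracks are infinite.

**Step 4: the forbidden function.** Let $U_*$ be the set of $p\in U$ with finite track and $p<p^\dagger$. For an edge $\{x,z\}$ of $L$, let $N(x,z)\in\mathbb Z/2$ be the total number of times it is crossed by the walks of the points of $U_*$. This count is finite by (1), since $\lambda$ is finite-to-one. Put
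$$\eta(x)=N(x,ax).$$
Clearly $\eta(ax)=\eta(x)$.

The sum $N(x,ax)+N(x,bx)$ is the number, modulo two, of endpoints of these walks at $x$. All endpoints lie in $P_0$. By Step 3, all but finitely many points of $P_0$ occur exactly once as an endpoint. Thus
$$\eta(x)+N(x,bx)=\mathbf 1_{P_0}(x)$$
for all but finitely many $x$. Add the equations for $x$ and $bx$. Exactly one of these two points lies in $P_0$, so
$$\eta(bx)=\eta(x)+1$$
for all but finitely many $x$.

It remains to show that $\eta$ has tame support. First, $a$ and $b$ carry tame sets to tame sets. This holds because each $\iota_i$ preserves or reverses the circular order of $D_i$, and an arc of that circular order is a union of at most two arcs of $L$.

Let $J$ be the interval of points having a given finite itinerary. The map $p\mapsto p^\dagger$ reverses order on $J$, so $J\cap U_*$ is an interval. Since $P_0$ is an arc, $\lambda(J\cap U_*)$ is tame.

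All walks starting from this set apply the same sequence of the bijections $a$, $b$ and $\mathrm{id}$. At any given time they therefore occupy distinct vertices, which form a tame set $Z$. If their next step has nonzero type, it contributes $\mathbf 1_Z+\mathbf 1_{aZ}$ to $\eta$. Otherwise it contributes nothing.

By Step 2, there are finitely many such contributions. So $\eta$ is a finite sum of indicator functions of tame sets, and its support is tame. This contradicts (L4). ∎

Section 3 and Propositions 3 and 4 prove the Theorem.

## 6. Remarks

**Every letter of $u$ is null-homotopic in $X$.** Use the spherical order, and give $x_n$ the exponent $(-1)^n$. Let $\rho=\{x_n:n\ge1\}$, and let $k$ be the type of the edge $x_0x_1$.

For $i\ne k$, the set $D_i\cap\rho$ is $\iota_i$-invariant, so its word is trivial in $\pi_1(X)$, as in Proposition 3. The word of $D_0\cap\rho$ is conjugate to a product of the other four, so the word of $D_k\cap\rho$ is trivial as well. The set $(D_k\cap\rho)\cup\{x_0\}$ is $\iota_k$-invariant, so its word is also trivial. Comparing these last two words gives $x_0=1$. By Lemma 2(1), every letter is trivial.

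Thus the torsion arises from the failure of well-definedness of transfinite products, the phenomenon studied in [B].

**Other orders.** The construction produces an element of order two. It does not decide whether elements of odd order can occur.
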